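\documentclass[leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\na}{\nabla}
\newcommand{\Lt}{\mathcal{L}_\tau}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\uln}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Finite Element Method for the Allen--Cahn Equation with Thin Interface:\\
Sharp Mesh Condition and Convergence past Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
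The Allen--Cahn equation with interface width $\ep$ is discretized by the standard finite element method (FEM) of any degree $p$ on quasi-uniform meshes, and by the backward Euler method with a step of order at most $\ep^2$. The discrete solutions are proved to converge to the level set flow by mean curvature, for all times and past all singularities, provided that $\Theta:=h^{2p}/\ep^{2p+1}\to0$. Neither a discrete maximum principle nor a spectral estimate is used. While the flow is smooth, the error in the interface is $O(\ep+\Theta)$, also in the presence of a driving force. The pollution term $\Theta$ is shown to be sharp: on certain quasi-uniform meshes, a front whose driving force is below a fixed multiple of $\Theta$ stays pinned forever. The main tool is a backward error estimate in the maximum norm which is uniform in time.
\end{abstract}

{\bf Key words.} Allen--Cahn equation, mean curvature flow, finite element method, preasymptotic error estimates, pollution effect, level set flow.

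{\bf AMS subject classifications.} 65M12, 65M15, 65M60, 35B25, 53E10.

\section{Introduction}
This paper deals with the Allen--Cahn equation, the basic phase field model of an interface driven by its curvature:
\begin{alignat}{2}
\partial_tu-\Delta u+\ep^{-2}f(u)&=0 &\quad&\text{in }\Omega\times(0,\infty),\qquad f(u)=(u^2-1)(2u+\ep g),\label{eq:AC}\\
u(\cdot,0)&=u_0 &&\text{in }\Omega.\label{eq:IC}
\end{alignat}
Here $0<\ep\ll1$ is the interface width, the constant $g\in[-1,1]$ is a driving force, and $\Omega=(\R/2\Z)^d$ with $d=2,3$. Neumann problems on a cube reduce to the periodic case by reflection. As $\ep\to0$, the solution tends to $1$ in a region $D(t)$ and to $-1$ outside it, and the boundary $\Gamma(t)$ moves with the outward normal velocity
\begin{equation}\label{eq:MCF}
V=-H+g,
\end{equation}
where $H$ is the sum of the principal curvatures \cite{Chen92,dMS95}. For $g=0$, Evans, Soner and Souganidis \cite{ESS92} proved that the convergence persists after singularities, the limit being the level set flow. This is a principal reason for computing with \eqref{eq:AC}. It raises two questions about the FEM. Does the method follow the flow through singularities? How small must the mesh size $h$ be in terms of $\ep$?

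A direct use of Gronwall's lemma gives error bounds with a factor $e^{Ct/\ep^2}$, and two ways around this are known. The first is restricted to monotone schemes. Nochetto and Verdi \cite{NV97} proved convergence past singularities for the double obstacle potential and mass-lumped linear elements obeying a discrete maximum principle, under the condition $\tau,h^2=o(\ep^3)$; for finite differences see \cite{CEGZ98}. The second way, due to Feng and Prohl \cite{FP03}, applies to the ordinary Galerkin method and yields bounds that are polynomial in $1/\ep$; see also \cite{KNS04,FW05,AL22}. It relies on a spectral estimate for the linearized operator \cite{Chen94,dMS95}, which is available while the interface is smooth. Bartels, M\"uller and Ortner \cite{BMO11} allow topological changes, but their bounds are polynomial only if the time integral of the principal eigenvalue grows at most logarithmically in $1/\ep$. This is observed for typical singularities and is not known in general. To our knowledge, no algebraic relation between $h$ and $\ep$ has been shown to give convergence of the Galerkin method past general singularities, and the sharp relation has been unknown even for smooth flows.

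For the Helmholtz equation with wave number $k$, the second question has a classical answer. Resolving the wave does not suffice, and the error of elements of degree $p$ contains the pollution term $k(kh)^{2p}$; see, e.g., \cite{DW15,GS25}. A pollution effect has also been studied for minimizers of the Ginzburg--Landau energy \cite{CH25}.

Our aim is to answer both questions. We show that the relevant quantity is exactly the Helmholtz pollution term with $k=1/\ep$:
\begin{equation}\label{eq:Theta}
\Theta:=\frac{h^{2p}}{\ep^{2p+1}}=k(kh)^{2p}.
\end{equation}
Let the mesh be quasi-uniform and let $\tau\le c_0\ep^2$. If $g=0$ and $\Theta\to0$, the FEM converges to the level set flow for all times (Theorem~\ref{thm:levelset}). While the flow is smooth, the Hausdorff distance between the discrete and the exact interface is $O(\ep+\Theta)$ (Theorem~\ref{thm:smooth}). Conversely, there are quasi-uniform meshes on which a front stays pinned as soon as $\Theta\ge C_*(|g|+\ep)$, however small $h/\ep$ may be (Theorem~\ref{thm:pin}). Thus $h=o(\ep^{1+1/(2p)})$ is the sharp mesh condition for the class of quasi-uniform meshes.

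The approach has parallels in the analysis of a nonlinear Helmholtz equation by Jiang, Li, Wu and Zou \cite{JLWZ22}. They run a continuous and a discrete sequence of problems side by side. An induction maintains the maximum norm bounds under which the linearized operator is stable, with explicit dependence on $k$. The two sequences are compared through Galerkin orthogonality, and pointwise information about the discrete one is drawn from the continuous equation with a small right-hand side. This leads to the condition that $k^3h^2$ be small, the model for our condition on $\Theta$ when $p=1$. We also compare two sequences, with time levels in place of Newton iterates. The obstacle is that the linearized Allen--Cahn operator has no usable stability estimate near a singularity. We therefore stabilize it by adding to the continuous problem a feedback term that pulls its solution towards the discrete one, and we prove that this term is only of size $\Theta/\ep$. In other words, the FE solution is uniformly close to an exact solution of a slightly forced problem (Theorem~\ref{thm:back}), and the latter obeys the maximum principle. The feedback is borrowed from data assimilation \cite{AOT14}. The doubling of the order in negative norms is classical \cite{Tho06}, and related uses of a continuous companion of the discrete solution are postprocessing \cite{GNT98} and elliptic reconstruction \cite{MN03}.

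Section~\ref{s:2} describes the limit problem and the FEM. Section~\ref{s:3} introduces the auxiliary problem and proves the backward error estimate. Section~\ref{s:4} derives the error estimate for the interface and the convergence past singularities. Section~\ref{s:5} gives the examples that show sharpness.

We write $A\ls B$ for $A\le CB$, where $C$ does not depend on $\ep$, $h$, $\tau$, $g$ or the time level. The $L^2$ inner product and norm are $(\cdot,\cdot)$ and $\norm{\cdot}$, and $\norm{v}_m=\norm{(1-\Delta)^{m/2}v}$ for $m\in\Z$. We always assume $\ep\le1$ and abbreviate
\[
\ka=h/\ep,\qquad s=\tau/\ep^2,\qquad q(z)=\tanh z .
\]
Note that $\ka^{2p}=\ep\Theta$, $q'=1-q^2$, $f(q)=q''-\ep gq'$ and $f'\ge-3$.

\section{The limit problem and its approximation}\label{s:2}

\subsection{The sharp interface limit}
Let $D_0\subset\Omega$ be a closed region with smooth boundary $\Gamma_0$. Fix a smooth function $\rho_0$ that is positive inside $D_0$, negative outside, and equal to the signed distance near $\Gamma_0$. We take $u_0=q(\rho_0/\ep)$, so that
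\begin{equation}\label{eq:u0}
|u_0|\le1,\qquad \norm{\na^ju_0}_{L^\infty}\le C_0\ep^{-j}\quad(1\le j\le p+3).
\end{equation}
Section~\ref{s:3} applies to every smooth $u_0$ satisfying \eqref{eq:u0}.

For $g=0$, let $\phi$ be the continuous viscosity solution \cite{CGG91,ES91} of
\begin{equation}\label{eq:LS}
\partial_t\phi=|\na\phi|\,\operatorname{div}\big(\na\phi/|\na\phi|\big),\qquad \phi(\cdot,0)=\rho_0 .
\end{equation}
The set $\{\phi=0\}$ is the level set flow of $\Gamma_0$. We use the following characterization.

\begin{lemma}[{Ilmanen \cite{Ilm93}, \cite[\S10]{Ilm94}}]\label{lem:ilm}
Let $K\subset\Omega\times[0,\infty)$ be closed, with time slices $K(t)$ and $K(0)\subset\Gamma_0$. Suppose that for every smooth mean curvature flow $\Sigma(t)$, $t'\le t\le t''$, of closed embedded hypersurfaces, $K(t')\cap\Sigma(t')=\emptyset$ implies $K(t)\cap\Sigma(t)=\emptyset$ for all $t\in[t',t'']$. Then $K\subset\{\phi=0\}$.
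\end{lemma}

\subsection{FEM and a comparison principle}
Let $\mathcal T_h$ be a conforming mesh of $\Omega$ made of simplices or of boxes. We assume that each element has diameter at most $C_1h$ and contains a ball of radius $h/C_1$. Let $V_h$ be the space of continuous functions that are piecewise in $\mathcal P_p$ (simplices) or $\mathcal Q_p$ (boxes), where $p\ge1$. Denote by $I_h$ the nodal interpolation and by $P_h$ the $L^2$ projection onto $V_h$. With $t_n=n\tau$, the FEM reads: set $u_h^0=P_hu_0$ and find $u_h^n\in V_h$, $n\ge1$, such that
\begin{equation}\label{eq:FEM}
\tau^{-1}(u_h^n-u_h^{n-1},v_h)+(\na u_h^n,\na v_h)+\ep^{-2}(f(u_h^n),v_h)=0\quad\forall v_h\in V_h .
\end{equation}
We always take $s\le1/4$. Since $f'\ge-3$, each step is then a strictly convex minimization problem and has a unique solution.

The scheme \eqref{eq:FEM} is not monotone in general, but its spatially continuous counterpart is. Put
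\[
\Lt v^n:=\tau^{-1}(v^n-v^{n-1})-\Delta v^n+\ep^{-2}f(v^n).
\]

\begin{lemma}\label{lem:comp}
For smooth functions, $v^{n-1}\le w^{n-1}$ and $\Lt v^n\le\Lt w^n$ imply $v^n\le w^n$.
\end{lemma}
\begin{proof}
A positive maximum $z$ of $v^n-w^n$ would satisfy $(\tau^{-1}-3\ep^{-2})z\le0$.
\end{proof}

\section{Backward error analysis of the FEM}\label{s:3}
Until the statement of Theorem~\ref{thm:back} we use the variables $x/\ep$ and $t/\ep^2$. The torus then has side $2/\ep$, the mesh size is $\ka$ and the time step is $s$. With $\delta v^n=(v^n-v^{n-1})/s$, the scheme becomes
\begin{equation}\label{eq:FEMs}
\mathcal R^n(v):=(\delta u_h^n,v)+(\na u_h^n,\na v)+(f(u_h^n),v)=0\quad\forall v\in V_h .
\end{equation}
We assume that $\ka$ and $s$ are sufficiently small. We also modify $f$ outside $[-3,3]$ so that it is smooth, increasing for $|u|\ge2$, and has bounded first and second derivatives. The modification is removed at the end.

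\subsection{An auxiliary problem}
Since the torus is large, we measure errors locally. For a point $x_0$, let
\[
\chi(x)=\chi_{x_0}(x)=\sum_{j\in(2/\ep)\Z^d}\exp\Big(-\sqrt{1+|x-x_0-j|^2}\Big),\qquad
\uln{v}_m=\sup_{x_0}\norm{\chi_{x_0}v}_m .
\]
Then $|\partial^\alpha\chi|\le C_\alpha\chi$ and $\norm{\chi}_{L^1}+\norm{\chi}\ls1$, while $\chi\gtrsim1$ on the unit ball about $x_0$. The weighted estimates for $P_h$ that we need are collected in Lemma~\ref{lem:Ph}.

Let $\eta$ be a smooth probability density supported in the unit ball, and let $\eta_\lambda(x)=\lambda^d\eta(\lambda x)$, where $\lambda\ge1$ will be fixed below. Alongside the discrete sequence we define a continuous one. Set $U^0=u_0$ and $e^n=u_h^n-U^n$, and let $U^n$ solve
\begin{equation}\label{eq:aux}
\delta U^n-\Delta U^n+f(U^n)=G^n,\qquad G^n:=\lambda\,\eta_\lambda*e^{n-1}\quad(n\ge1).
\end{equation}
By convexity and elliptic regularity, $U^n$ exists and is unique and smooth. Each derivative of $G^n$ at $x_0$ is the pairing of $e^{n-1}$ with a fixed smooth function supported in the unit ball about $x_0$. Hence
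\begin{equation}\label{eq:G}
\norm{G^n}_{C^{p+2}}\le C_\lambda\uln{e^{n-1}}_{-p}.
\end{equation}
The next three lemmas work under the induction hypothesis
\begin{equation}\label{eq:hyp}
\uln{e^{m-1}}_{-p}+\norm{G^m}_{C^{p+2}}\le\ka^p\quad\text{for }1\le m\le n.
\end{equation}
It is essential that the constants in the first two do not depend on $\lambda$. We begin with maximum norm bounds.

\begin{lemma}\label{lem:U}
Under \eqref{eq:hyp}, we have $|U^m|\le2$ and $\norm{U^m}_{C^{p+3}}\ls1$ for $0\le m\le n$, and $\norm{\delta U^m}_{C^{p+1}}\ls1$ for $1\le m\le n$.
\end{lemma}
\begin{proof}
Since $|G^m|\le1$ and $\pm f(u)\ge9$ for $\pm u\ge2$, evaluating \eqref{eq:aux} at the extrema of $U^m$ gives $|U^m|\le2$ by induction. With $J=(1+s-s\Delta)^{-1}$ we have
\[
U^m=J^mU^0+s\sum_{j=1}^mJ^{m-j+1}\big(G^j+U^j-f(U^j)\big),\qquad
J^j=\int_0^\infty\frac{t^{j-1}e^{-t}}{(j-1)!}\,e^{ts(\Delta-1)}\,dt .
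\]
As operators on $L^\infty$, $\norm{e^{t\Delta}}\le1$ and $\norm{\na e^{t\Delta}}\ls t^{-1/2}$. Summing under the integral gives
\[
s\sum_{j\ge1}\big(\norm{J^j}+\norm{\na J^j}\big)\ls\int_0^\infty e^{-t}(1+t^{-1/2})\,dt\ls1 .
\]
Derivatives commute with $J$. Therefore, for $0\le i\le p+2$,
\[
\norm{U^m}_{C^{i+1}}\ls1+\max_{j\le m}\norm{U^j-f(U^j)}_{C^i},
\]
and induction on $i$ bounds $U^m$ in $C^{p+3}$. The bound for $\delta U^m$ follows from \eqref{eq:aux}.
\end{proof}

\subsection{Error estimates for the auxiliary problem}
We first estimate the error in the energy norm.

\begin{lemma}\label{lem:H1}
Under \eqref{eq:hyp}, we have $\uln{e^m}_1\ls\ka^p$ for $0\le m\le n$.
\end{lemma}
\begin{proof}
Fix $\chi$ and split $e^m=\theta^m+\zeta^m$, where $\theta^m=P_he^m$ and $\zeta^m=P_hU^m-U^m$. Lemmas~\ref{lem:U} and~\ref{lem:Ph} give $\norm{\chi\zeta^m}_1+\norm{\chi\delta\zeta^m}_1\ls\ka^p$. By \eqref{eq:FEMs} and \eqref{eq:aux},
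\[
(\delta e^m,v_h)+(\na e^m,\na v_h)=-\big(f(u_h^m)-f(U^m)+G^m,v_h\big)\quad\forall v_h\in V_h .
\]
Take $v_h=P_h(\chi^2\psi)$ with $\psi\in V_h$. The first term equals $(\delta\theta^m,\chi^2\psi)$. Using \eqref{eq:A1}, \eqref{eq:A3} and $|G^m|\le\ka^p$, we obtain
\[
\big|(\delta\theta^m,\chi^2\psi)+(\na e^m,\chi^2\na\psi)\big|\ls\big(\norm{\chi\na e^m}+\norm{\chi\theta^m}+\ka^p\big)\norm{\chi\psi}.
\]
The choices $\psi=\theta^m=e^m-\zeta^m$ and $\psi=\delta\theta^m=\delta e^m-\delta\zeta^m$, with Young's inequality, yield
\begin{align*}
\delta\norm{\chi\theta^m}^2+\norm{\chi\na e^m}^2&\le C\big(\norm{\chi\theta^m}^2+\ka^{2p}\big),\\
\delta\norm{\chi\na e^m}^2+\norm{\chi\delta\theta^m}^2&\le C_2\big(\norm{\chi\na e^m}^2+\norm{\chi\theta^m}^2+\ka^{2p}\big).
\end{align*}
Hence $Y^m=\norm{\chi\na e^m}^2+(C_2+1)\norm{\chi\theta^m}^2$ satisfies
\[
\delta Y^m+Y^m+\norm{\chi\delta\theta^m}^2\le C\big(\norm{\chi\theta^m}^2+\ka^{2p}\big).
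\]
We insert $\norm{\chi\theta^m}\le\norm{\chi\theta^{m-1}}+s\norm{\chi\delta\theta^m}$ and absorb the last term, as $s$ is small. For any $\nu\in(0,1)$, interpolation and \eqref{eq:hyp} give
\[
\norm{\chi\theta^{m-1}}\ls\norm{\chi e^{m-1}}\le\nu\norm{\chi e^{m-1}}_1+C_\nu\norm{\chi e^{m-1}}_{-p}\ls\nu(Y^{m-1})^{1/2}+(C_\nu+1)\ka^p .
\]
With $\nu$ small we arrive at $\delta Y^m+Y^m\le\frac12Y^{m-1}+C\ka^{2p}$. Since $Y^0\ls\ka^{2p}$, it follows that $Y^m\ls\ka^{2p}$.
\end{proof}

Next we linearize about $U^m$. The feedback makes the linearized problem stable, and Galerkin orthogonality doubles the order.

\begin{lemma}\label{lem:neg}
There are constants $\lambda\ge1$ and $C_3$ such that $\uln{e^0}_{-p}\le C_3\ka^{2p}$ and, if $\lambda s\le1$ and \eqref{eq:hyp} holds, then $\uln{e^m}_{-p}\le C_3\ka^{2p}$ for $1\le m\le n$.
\end{lemma}
\begin{proof}
Fix $\chi$. For a smooth function $z$, let $\tilde z=\chi z-P_h(\chi z)$. By \eqref{eq:A2},
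\begin{equation}\label{eq:zt}
\norm{\chi^{-1}\tilde z}+\ka\norm{\chi^{-1}\na\tilde z}\ls\ka^j\norm{z}_j\quad(1\le j\le p+1).
\end{equation}
As $e^0=P_hu_0-u_0$ is orthogonal to $V_h$, we get $|(e^0,\chi z)|=|(e^0,\tilde z)|\ls\ka^{2p+1}\norm{z}_p$. This is the estimate for $m=0$.

For $m\ge1$ we regard $\mathcal R^m$ as a distribution. Then
\begin{equation}\label{eq:lin}
\delta e^m-\Delta e^m+f'(U^m)e^m+\lambda\,\eta_\lambda*e^{m-1}=\mathcal R^m-N^m,
\end{equation}
where $N^m=f(u_h^m)-f(U^m)-f'(U^m)e^m$. We claim that
\begin{equation}\label{eq:res}
\norm{\chi\mathcal R^m}_{-p-1}+\norm{\chi N^m}_{-p-1}\ls\ka^{2p}.
\end{equation}
Put $W=f(U^m)-\Delta U^m$, which is bounded in $C^{p+1}$. Since $\mathcal R^m$ vanishes on $V_h$ and $\tilde z$ is orthogonal to $V_h$,
\[
\mathcal R^m(\chi z)=\mathcal R^m(\tilde z)=(\na e^m,\na\tilde z)+\big(f(u_h^m)-f(U^m),\tilde z\big)+(W-P_hW,\tilde z).
\]
By Lemma~\ref{lem:H1}, \eqref{eq:zt} and \eqref{eq:A2}, each term is at most $C\ka^{2p}\norm{z}_{p+1}$ in modulus. Further, $|N^m|\ls|e^m|^2$ and $H^2\subset L^\infty$, so that
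\[
\norm{\chi N^m}_{-p-1}\ls\int\chi|e^m|^2\ls\uln{e^m}_0^2\ls\ka^{2p}.
\]
This proves \eqref{eq:res}.

Multiplying \eqref{eq:lin} by $\chi$, we find that $w^m=\chi e^m$ solves
\begin{equation}\label{eq:w}
\frac{w^m-(1-\lambda s)w^{m-1}}{s}+(1-\Delta)w^m=\mathcal F^m,
\end{equation}
with
\[
\mathcal F^m=\chi(\mathcal R^m-N^m)+B^mw^m+\lambda\int\eta_\lambda(y)\Big(w^{m-1}-\frac{\chi}{\chi(\cdot-y)}\,w^{m-1}(\cdot-y)\Big)dy .
\]
Here $B^m$ is a first order differential operator whose coefficients are formed from derivatives of $\log\chi$ and from $f'(U^m)$. They are bounded in $C^{p+1}$ by Lemma~\ref{lem:U}. For $|y|\le1/\lambda$ we have
\[
\norm{\chi/\chi(\cdot-y)-1}_{C^{p+1}}\ls\lambda^{-1},\qquad \norm{w-w(\cdot-y)}_{-p-1}\le\lambda^{-1}\norm{w}_{-p}.
\]
Hence, with $a_m=\norm{w^m}_{-p}^2$ and a constant $C_4$ independent of $\lambda$,
\[
\tfrac12\norm{\mathcal F^m}_{-p-1}^2\le C_4(a_m+a_{m-1}+\ka^{4p}).
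\]
Take the $H^{-p}$ inner product of \eqref{eq:w} with $w^m$. The right-hand side is at most $\norm{w^m}_{1-p}^2+\frac14\norm{\mathcal F^m}_{-p-1}^2$, and so
\[
a_m\le(1-\lambda s)a_{m-1}+C_4s(a_m+a_{m-1}+\ka^{4p}).
\]
We choose $\lambda=2C_4+1$. Then $(1-C_4s)a_m\le(1-C_4s-s)a_{m-1}+C_4s\ka^{4p}$, and induction gives $a_m\le\max\{a_0,C_4\ka^{4p}\}$.
\end{proof}

\subsection{The backward error estimate}
We now return to the original variables and the original $f$.

\begin{theorem}\label{thm:back}
There are positive constants $c_0$ and $C_B$, depending only on $d$, $p$, $C_0$ and $C_1$, with the following property. If $h\le c_0\ep$ and $\tau\le c_0\ep^2$, then there are smooth functions $U^n$ with $U^0=u_0$ such that
\begin{equation}\label{eq:back}
\norm{\Lt U^n}_{L^\infty}\le C_B\,\Theta/\ep\quad(n\ge1),\qquad
\norm{u_h^n-U^n}_{L^\infty}\le C_B\,\ka^{p-1/2}\quad(n\ge0).
\end{equation}
\end{theorem}
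\begin{proof}
Fix $\lambda$ as in Lemma~\ref{lem:neg}. Choose $c_0$ so small that the lemmas apply and $(1+C_\lambda)C_3c_0^p\le1$. If $\uln{e^m}_{-p}\le C_3\ka^{2p}$ for all $m<n$, then \eqref{eq:G} implies \eqref{eq:hyp}, and Lemma~\ref{lem:neg} gives the same bound for $m=n$. Hence it holds for every $n$, and $|G^n|\le C_\lambda C_3\ka^{2p}$. In the original variables $\Lt U^n=\ep^{-2}G^n$, which gives the first estimate.

In the scaled variables, the inverse inequality, the embedding $H^1\subset L^6$ and Lemma~\ref{lem:H1} give on every element $K$
\[
\norm{u_h^n-I_hU^n}_{L^\infty(K)}\ls\ka^{-d/6}\norm{u_h^n-I_hU^n}_{L^6(K)}\ls\ka^{-1/2}\uln{u_h^n-I_hU^n}_1\ls\ka^{p-1/2}.
\]
As $|U^n-I_hU^n|\ls\ka^{p+1}$, the second estimate follows. For small $c_0$ it implies $|u_h^n|\le3$. So the modification of $f$ is never active, and by uniqueness $u_h^n$ is the solution of \eqref{eq:FEM}.
\end{proof}

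\begin{remark}\rm
Theorem~\ref{thm:back} needs only the resolution condition $h\le c_0\ep$ and makes no assumption on the shape of the interface. It does not assert that $U^n$ is close to $u(\cdot,t_n)$. A forcing of size $\Theta/\ep$ can change the speed of the interface by an amount of order $\Theta$, and the resulting displacement may be much larger than $\ep$.
\end{remark}

\section{Error estimates for the interface}\label{s:4}
Throughout this section, $h\le c_0\ep$ and $\tau\le c_0\ep^2$, and $U^n$ is given by Theorem~\ref{thm:back}. Constants may depend on the smooth flow under consideration.

\subsection{Barriers}
Let $D(t)$, $t'\le t\le t''$, be closed regions whose boundaries $\Gamma(t)$ move smoothly by \eqref{eq:MCF}. Let $\rho$ be a smooth truncation of the signed distance to $\Gamma(t)$, positive inside $D(t)$. It equals the signed distance up to a distance $\rho_*>0$ from $\Gamma(t)$, and $|\rho|\ge\rho_*$ elsewhere. The law \eqref{eq:MCF} says that $\partial_t\rho-\Delta\rho-g$ vanishes on $\Gamma(t)$. Hence
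\begin{equation}\label{eq:rho}
|\partial_t\rho-\Delta\rho-g|\le C_5|\rho| .
\end{equation}
The barriers below are of the standard type; cf.\ \cite{Chen92,ESS92}.

\begin{lemma}\label{lem:bar}
There are constants $L\ge1$ and $\beta_0>0$ such that, for $L(\ep+\Theta)\le\beta\le\beta_0$, the functions
\[
v_\pm=q\Big(\frac{\rho\pm\alpha(t)}{\ep}\Big)\pm\ep\beta,\qquad \alpha(t)=\beta\big(e^{L(t-t')}-1\big),
\]
have the following property. If $U^m\le v_+(\cdot,t_m)$ for some $t_m\ge t'$, then $U^n\le v_+(\cdot,t_n)$ for $t_m\le t_n\le t''$. The same holds for the inequality $U^m\ge v_-(\cdot,t_m)$.
\end{lemma}
\begin{proof}
We treat $v=v_+$, the other case being symmetric. Given $L$, take $\beta_0$ so small that $\alpha\le\rho_*/2$ and $\alpha',\alpha''\le1$. With $q$ and its derivatives evaluated at $z=(\rho+\alpha)/\ep$,
\[
\partial_tv-\Delta v+\frac{f(v)}{\ep^2}
=\frac{q'}{\ep}\big(\partial_t\rho-\Delta\rho-g+\alpha'\big)+\frac{q''}{\ep^2}\big(1-|\na\rho|^2\big)+\frac{f(q+\ep\beta)-f(q)}{\ep^2}.
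\]
In the first term we use \eqref{eq:rho}, $|\rho|\le\ep|z|+\alpha$ and $|z|q'\ls1$. The second term vanishes unless $|z|\ge\rho_*/(2\ep)$, so it is bounded. Since $f'(u)=4-6(1-u^2)+2\ep gu$, the third term is at least $\beta(3-6q')/\ep$ when $\beta_0$, and hence $\ep$, is small. Replacing $\partial_tv$ by the backward difference costs at most $\tau\norm{\partial_t^2v}_{L^\infty}\ls\tau/\ep^2\ls1$. Altogether,
\[
\ep\,\Lt v(\cdot,t_n)\ge q'\,(\alpha'-C_5\alpha-6\beta)+3\beta-C_6\ep ,
\]
with $C_6$ independent of $L$. Since $\alpha'=L(\alpha+\beta)$, the choice $L=\max\{6,C_5,C_6,C_B\}$ makes the right-hand side at least $C_B\Theta$. The claim follows from \eqref{eq:back} and Lemma~\ref{lem:comp}.
\end{proof}

\subsection{Preasymptotic error estimates}
Let $\Gamma_h^n=\{u_h^n=0\}$, and let $\operatorname{dist}_H$ denote the Hausdorff distance.

\begin{theorem}\label{thm:smooth}
Suppose that the flow \eqref{eq:MCF} starting from $\Gamma_0$ is smooth on $[0,T]$. There are constants $c_1,C>0$ such that, if $\ep+\Theta\le c_1$ and $\tau\le c_0\ep^2$, then
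\begin{equation}\label{eq:err}
\operatorname{dist}_H\big(\Gamma_h^n,\Gamma(t_n)\big)\le C\Big(\ep+\frac{h^{2p}}{\ep^{2p+1}}\Big)\quad\text{for }0\le t_n\le T .
\end{equation}
\end{theorem}
\begin{proof}
Take $\beta=L(\ep+\Theta)$ and $t'=0$ in Lemma~\ref{lem:bar}. The functions $\rho(\cdot,0)$ and $\rho_0$ agree near $\Gamma_0$ and have the same sign elsewhere. So $u_0$ and $q(\rho(\cdot,0)/\ep)$ differ by an exponentially small amount, and $v_-\le U^0\le v_+$ at $t=0$. By Lemma~\ref{lem:bar} and \eqref{eq:back},
\[
v_-(\cdot,t_n)-C_B\ka^{p-1/2}\le u_h^n\le v_+(\cdot,t_n)+C_B\ka^{p-1/2}.
\]
For small $c_1$ we have $\ep\beta+C_B\ka^{p-1/2}\le\frac12<q(1)$. Hence $\pm u_h^n>0$ wherever $\pm\rho\ge\alpha+\ep$. Thus $\Gamma_h^n$ lies within distance $\alpha+\ep\ls\ep+\Theta$ of $\Gamma(t_n)$, and it meets every normal segment of this half-length centered on $\Gamma(t_n)$.
\end{proof}

\subsection{Convergence past singularities}
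Extend $u_h^n$ and $U^n$ to functions $u_h$ and $U$ on $\Omega\times[0,\infty)$ that are constant in time on each interval $[t_n,t_{n+1})$.

\begin{theorem}\label{thm:levelset}
Let $g=0$ and let $\phi$ solve \eqref{eq:LS}. Consider a sequence of discretizations with the same $p$ and $C_1$ along which
\[
\ep\to0,\qquad h^{2p}/\ep^{2p+1}\to0,\qquad \tau\le c_0\ep^2 .
\]
Then $u_h\to1$ uniformly on compact subsets of $\{\phi>0\}$, and $u_h\to-1$ uniformly on compact subsets of $\{\phi<0\}$.
\end{theorem}
\begin{proof}
By \eqref{eq:back} it suffices to treat $U$. We pass from smooth flows to the level set flow in the manner of \cite{BS98}. Let $\Oc_\pm$ be the union of all relatively open sets $W\subset\Omega\times[0,\infty)$ such that
\begin{equation}\label{eq:good}
\liminf\ \ep^{-1}\inf_W(\pm U-1)\ge0 .
\end{equation}
These two sets are open and disjoint, and \eqref{eq:good} holds on their compact subsets. Since $\pm f(\pm(1+a))\ge2a$ for $a\ge0$, comparison with constants gives
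\begin{equation}\label{eq:const}
|U|\le1+C_B\ep\Theta .
\end{equation}

\emph{Step 1.} Let $D(t)$, $t'\le t\le t''$, be a smooth flow of regions. Assume either that $D(t')\times\{t'\}\subset\Oc_+$, or that $t'=0$ and $D(0)\subset\{\rho_0>0\}$. We claim that $\operatorname{int}D(t)\times\{t\}\subset\Oc_+$ for $t'\le t\le t''$.

Continue the flow slightly beyond $t''$. Fix $\beta\in(0,\beta_0]$ and let $t_m$ be the first time level with $t_m\ge t'$. Far enough along the sequence, $U^m\ge1-\ep\beta\ge v_-(\cdot,t_m)$ on a fixed neighborhood of $D(t')$. Outside this neighborhood $\rho(\cdot,t_m)\le-c<0$, so by \eqref{eq:const} and $\Theta\to0$,
\[
v_-(\cdot,t_m)\le-1+2e^{-2c/\ep}-\ep\beta\le U^m .
\]
Lemma~\ref{lem:bar} gives $U^n\ge v_-(\cdot,t_n)$ at the later time levels. Let $W$ be a compact subset of $\{\rho>0\}$, contained in $\{t>t'\}$ if $t'>0$. If $\beta$ is so small that $\alpha\le\frac12\min_W\rho$, then $\liminf\ep^{-1}\inf_W(U-1)\ge-\beta$. Letting $\beta\to0$ proves the claim. The corresponding claim for $\Oc_-$ follows by changing the sign of $u$.

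\emph{Step 2.} Let $K$ be the complement of $\Oc_+\cup\Oc_-$. Step 1, applied to small shrinking balls, shows that $\{\pm\rho_0>0\}\times\{0\}\subset\Oc_\pm$. In particular $K(0)\subset\Gamma_0$.

Let $\Sigma(t)$ be a flow as in Lemma~\ref{lem:ilm} with $\Sigma(t')\cap K(t')=\emptyset$. We may assume that it is connected. Then $\Sigma(t')\times\{t'\}$ lies in one of the two sets, say $\Oc_+$, and so does $D(t')\times\{t'\}$ for every sufficiently thin closed tubular neighborhood $D(t')$ of $\Sigma(t')$. The boundary of a thin tube is smoothly close to a double cover of $\Sigma(t')$. By continuous dependence, its flow is smooth on $[t',t'']$. By the maximum principle, it remains embedded and disjoint from $\Sigma(t)$. It therefore bounds regions $D(t)$ with $\Sigma(t)\subset\operatorname{int}D(t)$, and Step 1 gives $\Sigma(t)\cap K(t)=\emptyset$. Lemma~\ref{lem:ilm} now shows that $K\subset\{\phi=0\}$.

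\emph{Step 3.} By Step 2, every component $W$ of $\{\phi>0\}$ lies in $\Oc_+$ or in $\Oc_-$. Suppose that $W$ does not meet $\{t=0\}$. For large $T$ and small $a>0$, the function $\phi-a/(T-t)$ attains a positive maximum over $W\cap\{t<T\}$ at an interior point. The viscosity inequality then gives $a/(T-t)^2\le0$, which is false. So $W$ meets $\{\rho_0>0\}\times\{0\}$, and $W\subset\Oc_+$. Likewise $\{\phi<0\}\subset\Oc_-$. Together with \eqref{eq:const}, this proves the theorem.
\end{proof}

\begin{remark}\rm
No assumption is made on the number or the type of the singularities. If the level set flow develops an interior, nothing is asserted there, just as in the result \cite{ESS92} for the equation itself. For $p=1$ the mesh condition is the one of \cite{NV97}, but it now applies without mass lumping or an angle condition, and the time step may be of order $\ep^2$.
\end{remark}

\section{The pollution effect}\label{s:5}
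In this section we show that the condition on $\Theta$ cannot be relaxed. Pinning is a familiar phenomenon in heterogeneous media \cite{DY06} and on grids that do not resolve the interface \cite{BY12}. Here it occurs although $h/\ep$ is arbitrarily small. The reason is that the discrete surface tension exceeds the exact one by an amount of order $\ka^{2p}$ which depends on the local mesh size.

\subsection{Two examples}
\emph{Example A (planar fronts).} Let $D_0=\{\frac12\le x_1\le\frac32\}$, and let $\rho_0$ be an even function of $x_1$ alone. Put $\xi=x_1-\frac12$ and $b=0$. We use a tensor product mesh that is even in $x_1$. The exact fronts move with speed $g$.

\emph{Example B (a circle).} Let $g=0$ and replace $\Omega$ by the planar annulus $\frac72<|x|<\frac92$ with the Neumann condition. Put $\xi=|x|-4$, $u_0=q(\xi/\ep)$ and $b=\frac14$. We use tensor product elements in polar coordinates. The exact interface is the circle of radius $\sqrt{16-2t}$. This example lies outside the periodic setting, and is included to show that the same threshold appears when the motion is due to curvature alone.

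Let $\gamma\in(0,1)$ and define $\ell$ by $e^{-\ell}=\gamma^{p+1}$. In both examples we divide the interval $|\xi|\le\frac12$ into cells with lengths in $[\gamma h/2,\gamma h]$ where $|\xi|\le\ell\ep$, and in $[h/2,h]$ elsewhere. In the other directions the spacing is uniform and comparable to $h$. Thus the mesh is refined by a fixed factor near the initial interface, and it is quasi-uniform with a constant depending only on $\gamma$.

Averaging a test function over the other directions gives a one-dimensional FE function. By uniqueness, $u_h^n$ therefore depends only on $\xi$. In Example A with $p=1$, the boxes may also be cut into simplices by the Kuhn triangulation, because invariance under the mesh translations again forces $u_h^n$ to depend on $x_1$ alone.

Put $y=\xi/\ep\in(-R,R)$, $R=1/(2\ep)$ and $\omega(y)=1+b\ep y\in[\frac78,\frac98]$. Define
\begin{gather*}
F(u)=\tfrac12(1-u^2)^2,\qquad \Phi(u)=u-\tfrac13u^3,\qquad \sigma=\Phi(1)-\Phi(-1)=\tfrac43,\\
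E_0(u)=\int_{-R}^R\omega\big(\tfrac12u'^2+F(u)\big)dy,\qquad \mu(u)=\int_{-R}^R\Phi(u)\,dy,\qquad E=E_0-\ep g\mu .
\end{gather*}
Then $u_h^n$ minimizes $E(u)+\frac1{2s}\int\omega(u-u_h^{n-1})^2dy$ over the one-dimensional FE space. With $Z(u)=u'-(1-u^2)$, completing the square as in the Modica--Mortola argument gives
\begin{equation}\label{eq:bog}
\int_{-z}^z\omega\big(\tfrac12u'^2+F(u)\big)=\frac12\int_{-z}^z\omega Z(u)^2+\big[\omega\Phi(u)\big]_{-z}^z-b\ep\int_{-z}^z\Phi(u).
\end{equation}
In the rest of this section the constants depend only on $p$. In particular, $c$, $C$ and the constants hidden in $\ls$ do not depend on $\gamma$. The first lemma says that a piecewise polynomial cannot make a transition without a defect.

\begin{lemma}\label{lem:defect}
Let $u$ be continuous and piecewise polynomial of degree $p$, with $\int u'^2\le4$. Suppose that $u$ runs from $-\frac14$ to $\frac14$ on an interval $I$ on which $|u|\le\frac14$, and that the cells meeting $I$ have lengths in $[\ka/2,\ka]$. If $\ka$ is small, then $\int_IZ(u)^2\gtrsim\ka^{2p}$.
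\end{lemma}
\begin{proof}
Define the nonzero polynomials $Q_1(u)=1-u^2$ and $Q_{j+1}=Q_j'Q_1$. Choose $[a_1,a_2]\subset[-\frac14,\frac14]$ with $a_1<a_2$ on which $Q_{p+1}$ has no zero. There is a subinterval of $I$ on which $u$ runs from $a_1$ to $a_2$ and stays between these values. Its length is at least $(a_2-a_1)^2/4$, so it contains at least $c/\ka$ cells.

On such a cell $K$, the function $Z=Z(u)$ is a polynomial of degree at most $2p$. Write $\norm{Z}_{L^\infty(K)}=\nu\ka^p$ and suppose that $\nu\le1$. The inverse inequality gives $|Z^{(j)}|\ls\nu$ for $j\le p$. Differentiating $u'=Q_1(u)+Z$ repeatedly, we get $u^{(j)}=Q_j(u)+O(\nu)$ for $j\le p+1$. Since $u^{(p+1)}=0$, this forces $\nu\gtrsim1$. Hence $\int_KZ^2\gtrsim\ka^{2p+1}$ in every case, and we sum over the cells.
\end{proof}

\subsection{Pinning of the discrete interface}

\begin{theorem}\label{thm:pin}
There are positive constants $\gamma$, $c_2$, $C_*\ge1$ and $C_7$, depending only on $p$, such that the following holds in both examples for all sufficiently small $\ep$. If
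\[
h\le c_2\ep,\qquad \tau\le\ep^2/4,\qquad \Theta\ge C_*(|g|+b+\ep),
\]
then for every $n\ge0$ the length of the set $\{\xi\in(-\frac12,\frac12):u_h^n>0\}$ differs from $\frac12$ by at most $C_7\ep$.
\end{theorem}
\begin{proof}
Put $A=|g|+b+\ep$, so that $\ep A\le\ka^{2p}/C_*$. We work in the variable $y$.

\emph{Step 1: the initial energy.} Up to exponentially small terms, $u_0=q$ and $|u_0^{(p+1)}|\ls e^{-2|y|}$. By the choice of $\ell$,
\[
\norm{u_0-I_hu_0}\ls(\gamma\ka)^{p+1},\qquad \norm{(u_0-I_hu_0)'}\ls(\gamma\ka)^p .
\]
The inverse inequality for $u_h^0-I_hu_0$ then gives $\norm{u_h^0-u_0}_{H^1}\ls(\gamma\ka)^p$. Since $Z(q)=0$ and $\mu(q)=0$, we obtain $|u_h^0|\le2$ and $|\mu(u_h^0)|\le1$, and $\norm{Z(u_h^0)}\ls(\gamma\ka)^p$ up to an exponentially small term. As $|\Phi|\le\frac23$ on $[-2,2]$, identity \eqref{eq:bog} with $z=R$ yields
\[
E(u_h^0)\le\sigma+C(\gamma\ka)^{2p}+\ep A .
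\]

\emph{Step 2: the shape of functions with low energy.} Let $M\ge2$ be a constant to be fixed. Let $u$ be a FE function with $E(u)\le E(u_h^0)$ and $|\mu(u)|\le M$. Then
\begin{equation}\label{eq:X}
E_0(u)\le\sigma+X,\qquad X:=C(\gamma\ka)^{2p}+(M+1)\ep A,
\end{equation}
and $X\le\sigma/100$ for small $c_2$ and $\ep$. Hence $\int(\frac12u'^2+F(u))\le1.16\,\sigma<2$. The same number $1.16\,\sigma$ bounds the total variation of $\Psi(u)$, where $\Psi(u)=\int_0^u|1-t^2|\,dt$. The identity $\frac23-\Phi(u)=\frac13(1-u)^2(2+u)$ shows that
\begin{equation}\label{eq:Phi}
|\Phi(u)\mp\tfrac23|\ls F(u)\quad\text{whenever }\pm u\ge-\tfrac34 .
\end{equation}
It follows that
\begin{equation}\label{eq:vol}
\text{each of the sets $\{u>0\}$ and $\{u<0\}$ has length }R+O(M).
\end{equation}
So there are points $y_\pm$ with $\pm u(y_\pm)>0$ and $F(u(y_\pm))\ls\ep$. After a reflection, which only changes the sign of $b$, we may assume that $y_-<y_+$.

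The net increase of $\Psi(u)$ from $y_-$ to $y_+$ is $\sigma-O(\ep)$, which leaves at most $0.17\,\sigma$ for all further variation. Let $y_1\in(y_-,y_+)$ be any point with $|u(y_1)|\le\frac14$. For $y\ge y_1$ we get $\Psi(u(y))\ge-\frac14-0.17\,\sigma$, and hence $u(y)\ge-\frac34$. Similarly $u\le\frac34$ for $y\le y_1$. By \eqref{eq:Phi},
\begin{equation}\label{eq:loc}
\int_{-R}^R\big|\Phi(u)-\tfrac23\sgn(y-y_1)\big|\le C_8,\qquad\text{and so}\qquad|\mu(u)+\sigma y_1|\le C_8,
\end{equation}
where $C_8\ge1$ is an absolute constant. We fix $M=\sigma(\ell+1)+C_8$.

\emph{Step 3: the barrier.} Suppose in addition that $|\mu(u)|=M$. By \eqref{eq:loc}, every point $y_1$ as above satisfies $\ell+1\le|y_1|\ls M$. The transition from $-\frac14$ to $\frac14$ therefore takes place on the coarse cells, and Lemma~\ref{lem:defect} gives
\begin{equation}\label{eq:low}
\int_{-R/2}^{R/2}Z(u)^2\ge c\,\ka^{2p}.
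\end{equation}
On the other hand, for $R/4\le z\le R$, we deduce from \eqref{eq:bog}, \eqref{eq:X}, \eqref{eq:Phi} and \eqref{eq:loc} that
\[
\int_{-z}^zZ(u)^2+\int_{z<|y|<R}F(u)\ls X+M\ep|b|+F(u(z))+F(u(-z)).
\]
First choose $z\in[R/4,R/2]$ for which the last two terms are $O(\ep)$. This gives $\int_{|y|>R/2}F(u)\ls X+M\ep$. We can then choose $z\in[R/2,R]$ for which they are $O(\ep X+M\ep^2)$. Consequently
\[
\int_{-R/2}^{R/2}Z(u)^2\ls X+M\ep A\ls\big(\gamma^{2p}+M/C_*\big)\ka^{2p}.
\]
This contradicts \eqref{eq:low} if we first choose $\gamma$ small, which fixes $M$, and then $C_*$ large. Hence no FE function satisfies both $E(u)\le E(u_h^0)$ and $|\mu(u)|=M$.

\emph{Step 4: conclusion.} The result of one step from $u_h^{n-1}$ with step size $s'\in(0,s]$ depends continuously on $s'$, tends to $u_h^{n-1}$ as $s'\to0$, and has energy at most $E(u_h^{n-1})$. So $u_h^n$ is joined to $u_h^0$ by a continuous path on which $E\le E(u_h^0)$. By Step 3, $|\mu(u_h^n)|<M$ for all $n$. The assertion is now \eqref{eq:vol}.
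\end{proof}

\begin{corollary}
In Example A, under the assumptions of Theorem~\ref{thm:pin},
\[
\operatorname{dist}_H\big(\Gamma_h^n,\Gamma(t_n)\big)\ge\tfrac12\big(|g|t_n-C_7\ep\big)\quad\text{for }t_n\le\tfrac14 .
\]
\end{corollary}
\begin{proof}
Let $r$ be the Hausdorff distance. On $|\xi|<\frac12$, the function $u_h^n$ has no zero farther than $r$ from $\xi=-gt_n$. The length of its positivity set is therefore within $2r$ of one of the numbers $0$, $1$, $\frac12\pm gt_n$. Now apply Theorem~\ref{thm:pin}.
\end{proof}

\begin{remark}\rm
(i) For $2C_*\ep\le\Theta\le1$ and $g=\Theta/(2C_*)$, the error is at least $\Theta t_n/(8C_*)\cdot2-C_7\ep/2$. The constant in \eqref{eq:err} is uniform in $g$ for these fronts and $T=\frac14$, so the pollution term there is attained.

(ii) If $h/\ep\to0$ but $\Theta$ stays above a positive number along a subsequence, then convergence fails for some fixed $g\ne0$. Hence, among discretizations with $h/\ep\to0$ and $\tau\le c_0\ep^2$, the FEM converges to all smooth flows \eqref{eq:MCF} on all quasi-uniform mesh families if and only if $\Theta\to0$. Particular meshes, such as uniform grids, may well do better; cf.\ \cite{CEGZ98}.
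\end{remark}

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\section*{Appendix: Weighted estimates for the $L^2$ projection}
We use the scaled variables of Section~\ref{s:3}. Estimates of this kind are classical \cite{CT87}, and we include the short proof.

\begin{lemma}\label{lem:Ph}
Let $w=\chi$ or $w=\chi^{-1}$, and let $\ka$ be sufficiently small. Then, for $1\le j\le p+1$ and $\psi\in V_h$,
\begin{align}
\norm{wP_hv}&\ls\norm{wv},\label{eq:A1}\\
\norm{w(v-P_hv)}+\ka\norm{w\na(v-P_hv)}&\ls\ka^j\norm{wv}_j,\label{eq:A2}\\
\norm{\chi^{-1}\na(\chi^2\psi-P_h(\chi^2\psi))}&\ls\norm{\chi\psi}.\label{eq:A3}
\end{align}
\end{lemma}
\begin{proof}
On each element, $w^2$ differs from a constant by a relative amount $O(\ka)$, and $I_h$ reproduces constant multiples of $\psi$. The inverse inequality therefore gives
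\begin{equation}\label{eq:A4}
\norm{w^{-1}r}+\ka\norm{w^{-1}\na r}\ls\ka\norm{w\psi},\qquad r:=w^2\psi-I_h(w^2\psi).
\end{equation}
For $\psi=P_hv$ we obtain
\[
\norm{w\psi}^2=(v,w^2\psi)+(\psi-v,r)\le\norm{wv}\norm{w\psi}+C\ka\big(\norm{w\psi}+\norm{wv}\big)\norm{w\psi},
\]
which proves \eqref{eq:A1}. By \eqref{eq:A1} and the inverse inequality, the left-hand side of \eqref{eq:A2} is at most
\[
C\big(\norm{w(v-v_h)}+\ka\norm{w\na(v-v_h)}\big)\quad\text{for every }v_h\in V_h .
\]
Taking the Scott--Zhang interpolant of $v$ gives \eqref{eq:A2}. Taking $w=\chi^{-1}$, $v=\chi^2\psi$ and $v_h=I_hv$, and using \eqref{eq:A4} with the weight $\chi$, gives \eqref{eq:A3}.
\end{proof}

\end{document}
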